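\documentclass[prb,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{sebo}{Seb\H{o}'s theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Zero-temperature criticality and a hyperscaling inequality for the
two-dimensional Ising spin glass with bimodal interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the square-lattice Ising spin glass with bimodal interactions is
critical at zero temperature: the spin-glass susceptibility and the finite-size
correlation length diverge as $L\to\infty$ and $T\to0$, in any order. We also
prove a hyperscaling inequality between the correlation length $\xi$ and the
thermal energy. Activated laws $C_{\rm V}\sim e^{-A\beta J}$ and
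$\xi\sim e^{n\beta J}$ require $A\le 2n$. Power laws $C_{\rm V}\sim T^{-\alpha}$
and $\xi\sim T^{-\nu}$ require $2\nu\ge1-\alpha$, and $\nu\ge1/2$ in any case.
In particular, an algebraic correlation length excludes every activated law for
the specific heat. No numerical input or scaling hypothesis is used.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The Edwards-Anderson model\cite{edwards} on the square lattice with couplings
$\pm J$ is one of the simplest spin glasses with an extensive ground-state
entropy. It is believed to be paramagnetic for all $T>0$ and critical at $T=0$.
The behavior of its free energy and correlation length near this point has been
disputed for decades.

Much of the early work assumed the activated laws
\begin{equation}
C_{\rm V}\sim\beta^2e^{-A\beta J},\qquad \xi\sim e^{n\beta J},\qquad \beta=1/T,
\label{eq:activated}
\end{equation}
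linked by the hyperscaling relation $A=2n$. Excitation energies are multiples of
$4J$, which suggests $A=4$. Saul and Kardar\cite{saul} supported this value, and
Houdayer\cite{houdayer} and Katzgraber and Lee\cite{kl} reported the matching
$n=2$. Wang and Swendsen\cite{wang} and Lukic {\em et al.}\cite{lukic} found
$A=2$ instead. Katzgraber, Lee, and Campbell\cite{source} then extrapolated
Monte Carlo data for the correlation length to $n=1$ and concluded that the free
energy scales nontrivially.

Later studies moved away from Eq.~(\ref{eq:activated}). J\"org
{\em et al.}\cite{jorg} argued that $\xi$ diverges as a power of $T$, as it does
for continuous couplings; see also Refs.~\onlinecite{klc07,toldin,fernandez}.
Thomas, Huse, and Middleton\cite{thm} combined exact partition functions with a
droplet argument. They obtained long-range order at $T=0$ and $C_{\rm V}\sim T^3$.

All of these conclusions rest on finite-size data and scaling assumptions. To our
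knowledge there is no proof that the correlation length of this model diverges at
all, nor of any form of hyperscaling. The difficulty is the degeneracy. With
continuous couplings the ground state is unique up to a global flip, so squared
correlations equal one at $T=0$. A degenerate system can instead remain
paramagnetic at $T=0$, as the kagome antiferromagnet does.\cite{suto} The closest
rigorous results known to us concern other quantities. For Gaussian couplings at
$T=0$, Chatterjee\cite{chatterjee} proved disorder chaos and a power-law lower
bound on the influence of boundary conditions. Berger and Tessler\cite{berger}
proved that unsatisfied bonds do not percolate at low temperature.

In this work we prove that the susceptibility and the correlation length diverge.
We also prove one half of hyperscaling, $A\le2n$, together with its power-law
analog. This is a zero-temperature counterpart of Josephson's
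inequality.\cite{josephson,sokal}

The proof uses a height function on the plaquettes whose level lines contain at
most one unsatisfied bond in any ground state. A long level line therefore
correlates distant spins. If all level lines were short, the height would have a
background value, and this would single out one of the two checkerboard
sublattices. We show that the disorder cannot sustain such a broken symmetry.
Several ingredients are borrowed. The use of matchings and their duals for planar
ground states goes back to Refs.~\onlinecite{bieche,barahona}. The height
function comes from a theorem of Seb\H{o},\cite{sebo} which refines Seymour's
theorem on packing cuts.\cite{seymour} The last step is a version of the argument
of Imry and Ma\cite{imry} and of Aizenman and Wehr.\cite{aw} The parity
obstruction is similar in spirit to Lieb-Schultz-Mattis constraints for disordered
quantum systems.\cite{fulga,kimchi}

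Section~\ref{sec:model} fixes the model and the notation.
Section~\ref{sec:results} states and proves the results, and
Sec.~\ref{sec:conclusions} discusses their scope.

\section{Model and Observables}
\label{sec:model}

We consider Ising spins $S_i=\pm1$ on an $L\times L$ torus with energy
\begin{equation}
{\cal H}=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j .
\end{equation}
The nearest-neighbor couplings are independent and equal to $\pm1$ with
probability $1/2$, so $J=1$. At $T=0$ the thermal average $\langle\cdots\rangle$
is uniform over the ground states. With $[\cdots]_{\rm av}$ the disorder average,
let
\begin{equation}
G_{L,T}(x)=[\langle S_0S_x\rangle^2]_{\rm av},\qquad
\chi_{\rm SG}({\bf k})=\sum_xG_{L,T}(x)e^{i{\bf k}\cdot x},\qquad
\xi_L^2=\frac{\chi_{\rm SG}(0)/\chi_{\rm SG}({\bf k}_{\min})-1}{4\sin^2(\pi/L)},
\end{equation}
where ${\bf k}_{\min}=(2\pi/L,0)$. Distances and diameters are measured in the
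maximum norm. In the thermodynamic limit we use the second-moment length and the
decay length,
\begin{equation}
\xi_\infty(T)=\liminf_{L\to\infty}\xi_L,\qquad
\xi(T)=\inf\Bigl\{\ell:\ \limsup_{L\to\infty}G_{L,T}(x)\le2e^{-|x|/\ell}
\text{ for all }x\Bigr\}.
\end{equation}
Both may be infinite, and the prefactor $2$ plays no role. Let $e_L(T)$ be the
mean energy per spin and $e_0=\lim_Le_L(0)$. The thermal energy is the integral
of the specific heat per spin:
\begin{equation}
\Delta e(T)=\limsup_{L\to\infty}e_L(T)-e_0
=\limsup_{L\to\infty}\int_0^TC_{\rm V}\,dT' .
\end{equation}
The free energy never exceeds the ground-state energy, and the entropy per spin
is at most $\ln2$. Hence
\begin{equation}
e_L(T)-e_L(0)\le T\ln2 .
\label{eq:entropy}
\end{equation}

We now pass to gauge-invariant variables on the infinite lattice. Label the
plaquettes by $\Z^2$, and identify each bond with the edge of $\Z^2$ joining the
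two plaquettes that it separates. A {\em path} is a self-avoiding path of
plaquettes. A {\em trail} is a walk on spin sites that repeats no bond. The box
of radius $r$ around the origin is $B(r)$, the outer neighbors of a set $U$ of
plaquettes form $\partial U$, and $\oplus$ denotes symmetric difference. The
constants $c$ and $C$ are positive and may change from line to line.

Each plaquette belongs to the set $\Theta$ of frustrated plaquettes independently
with probability $1/2$. The set $F$ of unsatisfied bonds is a
{\em $\Theta$-join}: a plaquette has an odd number of bonds in $F$ exactly when
it is in $\Theta$. A {\em state} is a translation-invariant law $\mu$ of such a
pair $(\Theta,F)$. Write $\mu^\Theta$ for the conditional law of $F$ given
$\Theta$. For a trail $\gamma$ from $x$ to $y$, the product $S_xS_y$ equals
$(-1)^{|F\cap\gamma|}$ up to a sign fixed by the couplings. We therefore define
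\begin{equation}
g_\mu^\Theta(x,y)=\Bigl(\int(-1)^{|F\cap\gamma|}\,d\mu^\Theta\Bigr)^2,\qquad
G_\mu(y-x)=\E\,g_\mu^\Theta(x,y),
\end{equation}
which do not depend on the choice of $\gamma$.

Let $\rho(\mu)$ be the mean number of bonds of $F$ per site, and put
\[
\rho_0=\inf_\mu\rho(\mu),\qquad \delta(\mu)=\rho(\mu)-\rho_0 .
\]
Then $e_0=-2+2\rho_0$. Indeed, limit points of ground states on tori are states.
Conversely, any state restricted to an open $L\times L$ box gives a trial
configuration on the torus, with an error $O(L)$ in the energy.

By compactness, any sequence of systems with $L_j\to\infty$ and temperatures
$T_j$ has a subsequence that converges locally to a state $\mu$. Along this
subsequence,
\begin{equation}
G_\mu(x)\le\liminf_jG_{L_j,T_j}(x),\qquad
2\delta(\mu)=\lim_je_{L_j}(T_j)-e_0 .
\label{eq:limit}
\end{equation}
To obtain the inequality, condition only on $\Theta\cap B(r)$ in the finite
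system. By Jensen's inequality this lowers the mean square. Then let
$j\to\infty$, and afterwards $r\to\infty$.

\section{Results}
\label{sec:results}

\subsection{Criticality and hyperscaling}

\begin{theorem}
\label{thm:critical}
For every $K$ there are $L_0$ and $T_0>0$ such that $\chi_{\rm SG}(0)\ge K$ and
$\xi_L\ge K$ whenever $L\ge L_0$ and $0\le T\le T_0$.
\end{theorem}

\begin{theorem}
\label{thm:hyper}
Let $\varphi$ be a positive continuous function with $\varphi(T)\to0$ as $T\to0$,
such that $\Delta e(T)\le\varphi(T)$ for small $T$. Then, along a sequence of
temperatures tending to zero,
\begin{equation}
\xi(T)\ge\frac{c}{\varphi(T)^{1/2}\,|\ln\varphi(T)|^2},\qquad
\xi_\infty(T)\ge\frac{c}{\varphi(T)^{1/4}\,|\ln\varphi(T)|}.
\end{equation}
\end{theorem}

Taking for $\varphi$ an exponential, a power of $T$, or the bound
(\ref{eq:entropy}) gives the following.

\begin{corollary}
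(i) If $\Delta e\le e^{-A\beta+o(\beta)}$ and $\xi\le e^{n\beta+o(\beta)}$, then
$A\le2n$.
(ii) If $\Delta e=O(T^{1-\alpha})$ and $\xi=O(T^{-\nu})$, then $2\nu\ge1-\alpha$.
(iii) The bound $\xi=O(T^{-\nu})$ is false for every $\nu<1/2$.
(iv) If $\xi$ or $\xi_\infty$ grows more slowly than every exponential in
$\beta$, then $\Delta e=O(e^{-A\beta})$ is false for every $A>0$.
\end{corollary}

Both theorems follow from a statement about arbitrary states. It says that low
energy and weak correlations cannot coexist on all scales. Put
$\Sigma_k(\mu)=\sum_{2^k<|x|<2^{k+2}}G_\mu(x)$.

\begin{theorem}
\label{thm:main}
For every sequence of states $\mu_0,\mu_1,\dots$,
\begin{equation}
\sum_{k\ge0}\bigl[\Sigma_k(\mu_k)+4^k\delta(\mu_k)\bigr]=\infty .
\end{equation}
In particular, $\sum_xG_\mu(x)=\infty$ for every state of minimal energy.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:critical} and \ref{thm:hyper} from
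Theorem~\ref{thm:main}]
Write $\chi=\chi_{\rm SG}(0)$ and $M_2=\sum_x|x|^2G_{L,T}(x)$, with $|x|\le L/2$.
Since $|\sin(\pi x_1/L)|\ge2|x_1|/L$, lattice symmetry gives
$\chi-\chi_{\rm SG}({\bf k}_{\min})\ge4M_2/L^2$. Also
$0\le\chi_{\rm SG}({\bf k}_{\min})\le\chi$, so $\xi_L^2\ge M_2/(\pi^2\chi)$. At
least half of $\chi$ comes from sites with $|x|^2\le2M_2/\chi$, and
$G_{L,T}\le1$. Therefore
\begin{equation}
\chi\le C(1+\xi_L^2),\qquad M_2\le C\xi_L^2(1+\xi_L^2).
\label{eq:moments}
\end{equation}
Suppose that $\chi$ stays bounded along a sequence with $L_j\to\infty$ and
$T_j\to0$. By Eqs.~(\ref{eq:entropy}) and (\ref{eq:limit}), a limit state has
$\delta(\mu)=0$ and $\sum_xG_\mu(x)<\infty$. This contradicts
Theorem~\ref{thm:main}. With Eq.~(\ref{eq:moments}),
Theorem~\ref{thm:critical} follows.

Next let $a_k=\inf_\mu[\Sigma_k(\mu)+4^k\delta(\mu)]$. Theorem~\ref{thm:main}
gives $\sum_ka_k=\infty$, so $a_k\ge k^{-2}$ for infinitely many $k$. For these
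$k$, choose $T_k\to0$ with $\varphi(T_k)=4^{-k}k^{-2}$. By Eq.~(\ref{eq:limit}),
\begin{equation}
\liminf_{L\to\infty}\sum_{2^k<|x|<2^{k+2}}G_{L,T_k}(x)
\ge a_k-\tfrac12\,4^k\Delta e(T_k)\ge\frac1{2k^2}.
\end{equation}
The left side is at most $C4^k\exp[-2^k/\xi(T_k)]$, so $\xi(T_k)\ge c2^k/k$.
Moreover $\liminf_LM_2\ge4^k/(2k^2)$, so Eq.~(\ref{eq:moments}) gives
$\xi_\infty(T_k)\ge c(2^k/k)^{1/2}$. Finally,
$2^k=\varphi(T_k)^{-1/2}/k$ and $k\le|\ln\varphi(T_k)|$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:main}.

\subsection{Potentials and level lines}
\label{sec:potentials}

A {\em height function} $\lambda:\Z^2\to\Z$ changes by exactly one across every
bond. Around a spin site its values read cyclically either $(i,i+1,i+2,i+1)$ or
$(i,i+1,i,i+1)$. In the first case, join the two bonds of the lowest plaquette,
and join the two bonds of the highest. In the second case, join the two bonds of
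each lower plaquette. This partitions all bonds into trails, the
{\em level lines}. With their corners rounded, the level lines are disjoint
simple curves. Each has a lower and a higher side. The plaquettes along the lower
side have a common height $i$ and are connected within $\{\lambda\le i\}$.

A finite level line $\gamma$ is called a {\em loop}. Let $I(\gamma)$ be the set of
plaquettes that it surrounds, and put
$\epsilon(\gamma)=(-1)^{|\Theta\cap I(\gamma)|}$. The loop is {\em even} if
$\epsilon(\gamma)=1$ and {\em odd} otherwise. For every $\Theta$-join $F$, the
number $|F\cap\gamma|$ has the parity of the loop. Give weight $-1$ to the bonds
of $F$ and $+1$ to all others, and write $w_F(P)$ for the weight of a path $P$.

A height function $\lambda$, taken up to an additive constant, is a
{\em potential} for $\Theta$ if there is a $\Theta$-join $F_\lambda$ with the
following properties.
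\begin{itemize}
\item[(P1)] No level line contains two bonds of $F_\lambda$.
\item[(P2)] A loop has its higher side inside if and only if it is even.
\item[(P3)] For every finite set $U$ and every $v\in U$, there is a path $P$
through $U$ from some $u\in\partial U$ to $v$ with
$w_{F_\lambda}(P)\le\lambda(v)-\lambda(u)$.
\end{itemize}
These properties are preserved under local limits. A random potential is
{\em stationary} if the joint law of $(\Theta,\lambda,F_\lambda)$ is invariant
under even translations, that is, those preserving the checkerboard coloring.

Potentials come from finite graphs. Let $H$ be a finite connected graph, and let
$\M(\Theta)$ be the least size of a $\Theta$-join in $H$. A join $F$ has this size
if and only if no cycle has negative weight. For such an $F$, fix a root $o$, and
let $\lambda(v)$ be the least weight of a path from $o$ to $v$. A
$\Theta$-join and a $(\Theta\oplus o\oplus v)$-join differ by such a path together
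with cycles, so
\begin{equation}
\lambda(v)=\M(\Theta\oplus o\oplus v)-\M(\Theta).
\label{eq:distance}
\end{equation}
We use the following result of Ref.~\onlinecite{sebo}, which is also stated as
Proposition~2.4 and Theorem~2.8 of Ref.~\onlinecite{kita}.

\begin{sebo}
If $H$ is bipartite, then $\lambda$ changes by exactly one across every edge. If
$D$ is a connected component of the subgraph induced by $\{\lambda\le i\}$, then
the number of edges of $F$ leaving $D$ is zero if $o\in D$, and one otherwise.
\end{sebo}

\begin{lemma}
\label{lem:finite}
Suppose that $H$ is bipartite and contains a box $V$ of plaquettes, each with
exactly its four lattice edges, and that $o\notin V$. Then $\lambda$ and $F$
satisfy (P1)--(P3) for all pieces of level lines, loops, and sets $U$ inside $V$.
\end{lemma}

\begin{proof}
All bonds of a piece of a level line leave the same component $D$. This gives
(P1).

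For (P2), let $u$ be a plaquette on the lower side of a loop $\gamma$, and put
$\Theta_u=\Theta\oplus o\oplus u$. By Eq.~(\ref{eq:distance}), the distance
function for $\Theta_u$ with root $u$ is $\lambda-\lambda(u)$. The component $D$
now contains the root, so a minimal $\Theta_u$-join avoids $\gamma$. Thus
$|\Theta_u\cap I(\gamma)|$ is even. Since $o\notin I(\gamma)$, the loop is even
for $\Theta$ exactly when $u\notin I(\gamma)$.

For (P3), take a lightest path from $o$ to $v$, and let $u$ be its last vertex
outside $U$. The part up to $u$ weighs at least $\lambda(u)$, so the remainder
weighs at most $\lambda(v)-\lambda(u)$.
\end{proof}

To construct a stationary potential, take for $H$ a large box with the root in a
corner. Choose $\Theta$ at random, adjusting it at the root to make $|\Theta|$
even. Shift the box uniformly at random and pass to a subsequential local limit.

For any join $F$ and any height function, we {\em mark} all bonds of $F$ except
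the lexicographically first one on each odd loop. A piece of a level line without
marks contains at most one bond of $F$. Below, densities are expected numbers per
site. By the mass-transport principle, the density of a family of loops does not
depend on which bond represents each loop.

\begin{lemma}
\label{lem:marks}
For a stationary potential, the odd loops and the bonds of $F_\lambda$ both have
density $\rho_0$. If $F$ is drawn from $\mu^\Theta$ independently of the
potential, the marks have density $\delta(\mu)$.
\end{lemma}

\begin{proof}
A stationary process cannot select exactly one bond on an infinite line, again by
mass transport. By (P1), $F_\lambda$ therefore consists of one bond on each odd
loop. Call its density $\rho_*$. Averaging its law over the two classes of
translations gives a state, so $\rho_*\ge\rho_0$. For any state $\mu$ the marks
have density $\rho(\mu)-\rho_*\ge0$. Hence $\rho_*=\rho_0$.
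\end{proof}

\subsection{Weak correlations force short level lines}
\label{sec:short}

From now on we assume, for a contradiction, that there are states $\mu_k$ with
\begin{equation}
\sum_kb_k<\infty,\qquad b_k=\Sigma_k(\mu_k)+4^k\delta(\mu_k).
\label{eq:assume}
\end{equation}
At scale $k$ we write $s=s_k=24\cdot2^k$. A trail $\gamma$ is {\em long} if its
diameter is at least $s/2$. It is {\em taut} if
$\mu_k^\Theta(|F\cap\gamma|\le1)\ge7/8$. A height function is {\em good at scale
$k$} for $\Theta$ if:
\begin{itemize}
\item[(a)] $B(50s)$ contains no long taut trail;
\item[(b)] no level line of diameter at least $s$ meets or surrounds $B(40s)$;
\item[(c)] with $\mu_k^\Theta$-probability at least $15/16$, there is no mark in
$B(50s)$.
\end{itemize}

\begin{lemma}
\label{lem:good}
A stationary potential is good at all scales $k\ge j$ with probability at least
$1-C\sum_{k\ge j}b_k$. The number $N$ of loops surrounding the origin has finite
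mean.
\end{lemma}

\begin{proof}
Put $t=2^k$. A long trail contains four consecutive pieces, each of which ends at
distance $3t$ from its own starting point. If the trail is taut, then with
probability at least $7/8$ three of the pieces avoid $F$. So some fixed piece
avoids $F$ with probability at least $21/32$. Any two sites on that piece satisfy
\[
g_{\mu_k}^\Theta(x,y)\ge(5/16)^2>1/11 .
\]
Choose sites $x_i$ on the piece at distance $i$ from its start. The $t^2$ pairs
$(x_i,x_{i'})$ with $0\le i<t$ and $2t\le i'<3t$ have $t<|x_i-x_{i'}|<4t$. A site
lies on at most four bond-disjoint trails. Hence the largest number of
bond-disjoint long taut trails in $B(50s)$ is at most
\begin{equation}
\frac{44}{t^2}\sum_{x\in B(50s)}\ \sum_{y:\,t<|x-y|<4t}g_{\mu_k}^\Theta(x,y).
\end{equation}
The mean of this expression is at most $C\Sigma_k(\mu_k)$. This controls (a).

By Lemma~\ref{lem:marks}, the mean number of marks in $B(50s)$ is at most
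$C4^k\delta(\mu_k)$. Markov's inequality then controls (c).

Every level line of diameter at least $s$ that meets $B(40s)$ has a long piece in
$B(50s)$, and the pieces of different lines are bond-disjoint. A piece that is
not taut contains a mark with $\mu_k^\Theta$-probability at least $1/8$. The mean
number of such lines is therefore at most $Cb_k$. A loop around the origin with
diameter in $[s_k,s_{k+1})$ lies in $B(2s_k)$, so it is one of the lines just
counted. Summing over scales controls (b). At most $24$ loops of diameter less
than $s_0$ surround the origin, so also $\E N\le24+C\sum_kb_k$.
\end{proof}

Thus, almost surely, all level lines of a stationary potential are loops, and
finitely many of them surround each plaquette. For a potential with these two
properties, the plaquettes surrounded by no loop form the {\em sea}. A path
between two points of the sea enters each loop as often as it leaves it, so the
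potential is constant on the sea. We {\em normalize} it to vanish there and
denote it by $h$. The sea then lies in one checkerboard sublattice, and (P2) gives
\begin{equation}
h(v)=\sum_{\gamma:\,v\in I(\gamma)}\epsilon(\gamma),\qquad \E|h(v)|<\infty
\text{ in the stationary case}.
\label{eq:height}
\end{equation}

Suppose that a path $P$ from $u$ to $v$ crosses only loops without marks. If it
crosses a loop $j\ge1$ times, these crossings weigh $j$ in total for an even
loop, and at least $j-2$ for an odd loop. The number $j$ is odd exactly when the
loop separates $u$ from $v$. Therefore
\begin{equation}
w_F(P)\ge\sum_{\gamma\text{ separates }u\text{ from }v}\epsilon(\gamma).
\label{eq:path}
\end{equation}
The right side equals $h(u)+h(v)$ if no loop surrounds both endpoints. The same
count shows that a cycle crossing only unmarked loops has nonnegative weight.

The {\em hull} $U$ of a box $V$ is the union of $V$ with all sets $I(\gamma)$ that
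meet $V\cup\partial V$. It is finite. Only one curve crosses a given bond, so
$\partial U$ lies in the sea. Consequently the bonds touching $U$ are exactly the
bonds of the loops with $I(\gamma)\subset U$.

For any finite set $U$, let $\M_U(\Theta)$ be the least size of a set of bonds
that has the parities prescribed by $\Theta$ at all plaquettes of $U$. It depends
only on $\Theta\cap U$.

\begin{lemma}
\label{lem:hull}
Let $h$ be a normalized potential for $\Theta$, let $U$ be a hull, and let
$v\in U$. Then
\begin{equation}
h(v)=\M_U(\Theta\oplus v)-\M_U(\Theta).
\label{eq:hull}
\end{equation}
Moreover, suppose that a join $F$ has the parities of $\Theta$ on $U$ and no mark
on the bonds touching $U$. Then $h(v)$ is the least $F$-weight of a path through
$U$ from $\partial U$ to $v$.
\end{lemma}

\begin{proof}
Among the bonds touching $U$, such an $F$ has one on each odd loop and no others.
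Every competitor needs a bond on each of these loops, so $F$ attains
$\M_U(\Theta)$. Contract the complement of $U$ to a single root. By
Eq.~(\ref{eq:distance}), the least path weight equals the right side of
Eq.~(\ref{eq:hull}), whichever such $F$ is used. For $F=F_h$ it is at most $h(v)$
by (P3), and at least $h(v)$ by Eq.~(\ref{eq:path}).
\end{proof}

\subsection{Comparison of potentials}
\label{sec:comparison}

In this subsection the scale $k$ is fixed. The potentials may belong to different
sets of frustrated plaquettes, provided that all these sets agree with $\Theta$ in
$B(50s)$.

\begin{lemma}
\label{lem:min}
Let $h_1,\dots,h_m$ be normalized potentials that satisfy (b) and whose seas lie
in the same sublattice. Let $F$ be a $\Theta$-join that has no mark in $B(50s)$
for any of them. Then $f=\min_ih_i$ and $F$ satisfy (P1)--(P3) inside $B(30s)$.
\end{lemma}

\begin{proof}
Let $W$ be the set of plaquettes in $B(39s)\setminus B(31s)$ that belong to at
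least one of the seas, and let $v\in B(31s)$. By Eq.~(\ref{eq:path}), a path in
$B(39s)$ from the sea of $h_i$ to $v$ weighs at least $h_i(v)$. Apply
Lemma~\ref{lem:hull} to the $h_i$-hull of $B(31s)$, whose outer boundary lies in
$W$. It shows that the weight $h_i(v)$ is attained by a path starting in $W$. So
$f(v)$ is the least weight of a path in $B(39s)$ from $W$ to $v$.

Add a root to the graph $B(39s)$, and connect it to each point of $W$ by a
separate chain of $\ell$ new edges of weight $+1$. The new graph is bipartite,
because $W$ lies in one sublattice. For large $\ell$ it has no negative cycle.
The distance from the root equals $\ell+f$ on $B(31s)$, and
Lemma~\ref{lem:finite} applies.
\end{proof}

\begin{lemma}
\label{lem:propagate}
Let $h$ and $h'$ be normalized potentials that are both good at scale $k$ for
$\Theta$. If they agree on $B(10s)$, then they agree on $B(20s)$.
\end{lemma}

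\begin{proof}
The two seas lie in the same sublattice, since $h(0)=h'(0)$. Put $f=\min(h,h')$.
By (c), with $\mu_k^\Theta$-probability at least $7/8$ the join $F$ has no mark in
$B(50s)$ for either potential. By Lemma~\ref{lem:min}, every piece of a level line
of $f$ in $B(30s)$ is therefore taut. By (a), every level line of $f$ that meets
$B(29s)$ is a loop of diameter less than $s$.

Let $X$ be the set of plaquettes in $B(28s)$ surrounded by none of these loops.
Then $f$ is constant on $X$. By (b), the sea of $h$ has a point in $B(2s)$. This
point belongs to $X$, because $f=h$ on $B(10s)$. So $f=0$ on $X$, which means
\begin{equation}
h\ge0\quad\text{and}\quad h'\ge0\quad\text{on }X.
\label{eq:nonneg}
\end{equation}
A path in $B(28s)$ that avoids $X$ stays inside a single outermost loop, and so
has diameter less than $s$.

Fix one join $F$ without marks as above. Let $v\in B(20s)$, and let $U$ be the
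$h$-hull of $B(25s)$. Lemma~\ref{lem:hull} gives a path of weight $h(v)$ from
$\partial U$ to $v$. Before it first comes within distance $2s$ of $v$, this path
visits some $u\in X$. By Eq.~(\ref{eq:path}) for $h$, the part up to $u$ weighs at
least $h(u)$. No loop of $h'$ surrounds both $u$ and $v$. By Eq.~(\ref{eq:path})
for $h'$, the remaining part weighs at least $h'(u)+h'(v)$. With
Eq.~(\ref{eq:nonneg}) we obtain
\[
h(v)\ge h(u)+h'(u)+h'(v)\ge h'(v).
\]
Exchanging $h$ and $h'$ gives equality.
\end{proof}

\subsection{A potential determined by the disorder}

\begin{lemma}
\label{lem:factor}
There are normalized stationary potentials $h_\Theta$ and $\tilde h_\Theta$, both
measurable functions of $\Theta$, such that $h_\Theta(0)-\tilde h_\Theta(0)$ is
odd almost surely.
\end{lemma}

\begin{proof}
Normalize the stationary potential constructed in Sec.~\ref{sec:potentials}, and
let $\pi_\Theta$ be its conditional law given $\Theta$. By Lemma~\ref{lem:good},
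$\pi_\Theta$ is carried by potentials that are good at all scales from some $j$
on. Fix $\Theta$ and $j$. By repeated use of Lemma~\ref{lem:propagate}, such a
potential is determined by its restriction to $B(10s_j)$. There are countably
many restrictions, so $\pi_\Theta$ is purely atomic.

For each of the two sublattices, consider the largest mass of an atom whose sea
lies in that sublattice. This mass is invariant under even translations, so it is
almost surely constant by ergodicity. For at least one sublattice it is positive.
Let $f_\Theta$ be the pointwise minimum of the finitely many atoms that have this
sublattice and this mass.

Draw $F$ from $\mu^\Theta$ for a state with $\delta(\mu)=0$, which exists by
Lemma~\ref{lem:marks}. By the same lemma, almost surely $F$ has no mark for any
atom. Lemma~\ref{lem:min} then applies at all large scales and shows that
$f_\Theta$, with the join $F$, is a stationary potential. Let $h_\Theta$ be its
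normalization. By ergodicity, the sea of $h_\Theta$ lies in a deterministic
sublattice. Define
\[
\tilde h_\Theta(v)=h_{\Theta-e_1}(v-e_1),\qquad e_1=(1,0).
\]
Its sea lies in the other sublattice, so $h_\Theta-\tilde h_\Theta$ is odd
everywhere.
\end{proof}

\subsection{Reversing the frustration of one plaquette}

Equation~(\ref{eq:hull}) suggests that $h(0)$ changes sign when the frustration at
the origin is reversed. This is not automatic, because the reversal could also
move the sea. The next lemma shows that the sign change does hold.

\begin{lemma}
\label{lem:flip}
If a normalized stationary potential $h_\Theta$ is a measurable function of
$\Theta$, then $h_{\Theta\oplus0}(0)=-h_\Theta(0)$ almost surely.
\end{lemma}

\begin{proof}
Fix a large integer $m$, and put $s=s_k$ and $r=ms$. We will let $k\to\infty$.
The set $\Theta'=\Theta\oplus r\Z^2$ has the same law as $\Theta$. Write
$h=h_\Theta$ and $h'=h_{\Theta'}$.

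The loops of $h'$ that are odd for $\Theta'$ have density $\rho_0$. A loop has the
same parity for $\Theta$ and $\Theta'$ unless it surrounds a point of $r\Z^2$. So,
if $F$ is drawn from $\mu_i^\Theta$, the marks made by $h'$ have density at most
\begin{equation}
\delta(\mu_i)+\E N/r^2 .
\label{eq:cross}
\end{equation}

Choose $z$ uniformly among the even points of a period cell of $r\Z^2$ centered at
the origin. Call $z$ {\em defective} if $h\ne h'$ somewhere in $z+B(20s)$. Fix
$j<k$. By Lemma~\ref{lem:propagate}, applied around $z$ at the scales
$j,\dots,k$, a defective $z$ requires one of three events.
\begin{enumerate}
\item The box $z+B(50s)$ meets $r\Z^2$. This has probability at most $C/m^2$.
\item The potentials differ somewhere in $z+B(10s_j)$. This has probability
tending to zero as $k\to\infty$. Indeed, the restriction of $h_\Theta$ to a fixed
box is approximated in probability by a function of $\Theta$ in a larger fixed
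box. With probability tending to one, $\Theta$ and $\Theta'$ agree on that larger
box around $z$.
\item One of $h$, $h'$ is not good for $\Theta$ around $z$ at some scale
$i\in[j,k]$. Use Lemma~\ref{lem:good}, except that condition (c) for $h'$ is
estimated by Eq.~(\ref{eq:cross}). The probability is at most
$C\sum_{i\ge j}b_i+C\sum_{i\le k}4^i/r^2\le C\sum_{i\ge j}b_i+C/m^2$.
\end{enumerate}
Let $k\to\infty$ and then $j\to\infty$. The mean fraction of defective points is
asymptotically at most $C/m^2$, with $C$ independent of $m$.

Consider the boundaries of the boxes $B(100ls)$ for $1\le l\le m/400$. If
$h\ne h'$ somewhere within distance $5s$ of one of them, then at least $s^2$
nearby points $z$ are defective. If this happens for every $l$, the defective
fraction is at least $c/m$. By Markov's inequality, that event has asymptotic
probability at most $C/m$. Also, by Lemma~\ref{lem:good}, with probability tending
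to one no level line of $h$ or $h'$ of diameter at least $s$ meets or surrounds
$B(r)$.

Outside these exceptional events, $h$ and $h'$ have the same loops near the
boundary of some box $B(100ls)$. This box then has the same hull $U$ for both
potentials, and $U\cap r\Z^2=\{0\}$. Applying Eq.~(\ref{eq:hull}) twice,
\begin{equation}
h'(0)=\M_U(\Theta)-\M_U(\Theta\oplus0)=-h(0).
\end{equation}
Finally, $\Theta'$ and $\Theta\oplus0$ have the same law and agree on $B(r/2)$. By
local approximation, $h'(0)\to h_{\Theta\oplus0}(0)$ in probability as
$k\to\infty$. The claimed identity thus fails with probability at most $C/m$, and
$m$ is arbitrary.
\end{proof}

\subsection{The two sublattices cannot coexist}

We now complete the proof of Theorem~\ref{thm:main}. Let $h$ and $\tilde h$ be as
in Lemma~\ref{lem:factor}, and put $q=h_\Theta(0)-\tilde h_\Theta(0)$. This
variable is integrable and never zero. By Lemma~\ref{lem:flip} its law is
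symmetric. Approximating the event $\{q>0\}$, we find an event $\Q$ that depends
only on $\Theta$ in a fixed box and satisfies
\begin{equation}
\kappa:=\E[q\,\ind_\Q]>0 .
\end{equation}
We will reverse the frustration at a few places where $\Q$ occurs. The two
potentials then give incompatible bounds on the change of the ground-state energy.

We first derive these bounds. Let $\Lambda=B(L)$ and $L>4R$. Let $\Gamma$ be the
set of loops of $h_\Theta$ with $I(\gamma)\subset\Lambda$. For any $\Theta'$, the
number of loops in $\Gamma$ that are odd for $\Theta'$ is a lower bound for
$\M_\Lambda(\Theta')$. For $\Theta'=\Theta$ this bound is exact up to $CL$. To see
this, use $F_h$ as a competitor. Every loop outside $\Gamma$ that has a bond
touching $\Lambda$ passes through a spin site on the boundary of $\Lambda$. There
are at most $CL$ such loops, and each has at most one bond of $F_h$. Hence, for
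$Y\subset B(L/2)$,
\begin{equation}
\M_\Lambda(\Theta\oplus Y)-\M_\Lambda(\Theta)\ge-CL+
\sum_{\gamma\in\Gamma:\ |Y\cap I(\gamma)|\text{ odd}}\epsilon(\gamma).
\end{equation}

Compare the last sum with
$\sum_{v\in Y}h_\Theta(v)=\sum_\gamma\epsilon(\gamma)|Y\cap I(\gamma)|$. A loop of
diameter at most $R$ that surrounds exactly one point of $Y$ contributes equally
to both. For any other loop the contributions differ by at most
$|Y\cap I(\gamma)|$. Let $N_R(v)$ be the number of loops of diameter greater than
$R$ around $v$, and put $\psi_v(\Theta)=h_\Theta(v)-N_R(v)$. Let $D_R$ be the
number of points of $Y$ within distance $R$ of another point of $Y$. At most $R$
loops of diameter at most $R$ surround a given plaquette. Therefore
\begin{equation}
\M_\Lambda(\Theta\oplus Y)-\M_\Lambda(\Theta)\ge
\sum_{v\in Y}\psi_v(\Theta)-CL-RD_R .
\end{equation}
Define $\tilde N_R$ and $\tilde\psi$ in the same way from $\tilde h$. Apply the
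same inequality with $\tilde h$, starting from $\Theta'=\Theta\oplus Y$ and
reversing $Y$ again. The sum of the two inequalities is
\begin{equation}
\sum_{v\in Y}\bigl[\psi_v(\Theta)+\tilde\psi_v(\Theta')\bigr]\le C_0L+2RD_R,
\label{eq:boundary}
\end{equation}
where $C_0$ is an absolute constant. By Lemma~\ref{lem:good} we can fix $R$ so
large that $\E N_R(0)+\E\tilde N_R(0)\le\kappa/2$.

We now choose $Y$. Take an even integer $d$ so large that the translates $\Q_v$ of
$\Q$, for $v\in d\Z^2$, depend on disjoint boxes centered at the points $v$. Let
$Z=d\Z^2\cap B(L/2)$. Fix $\tau>0$ and put $p=\tau|Z|^{-1/2}$. Include each
$v\in Z$ for which $\Q_v$ occurs in $Y$, independently with probability $p$. Then
$\E D_R=O(p^2|Z|)=O(1)$ as $L\to\infty$. We claim that, in probability,
\begin{equation}
\frac1{p|Z|}\sum_{v\in Y}\psi_v(\Theta)\to\E[\psi_0\ind_\Q],\qquad
\frac1{p|Z|}\sum_{v\in Y}\tilde\psi_v(\Theta')\to\E[\tilde\psi_0\ind_{\Q'}],
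\label{eq:lln}
\end{equation}
where $\Q'=\{\Theta:\Theta\oplus0\in\Q\}$.

For the first limit, condition on $\Theta$. The conditional mean is
$|Z|^{-1}\sum_{v\in Z}\psi_v\ind_{\Q_v}$, which converges by the ergodic theorem.
For bounded $\psi$ the conditional variance is $O(1/(p|Z|))$, which tends to zero.
For integrable $\psi$, truncate, and bound the remainder by the conditional Markov
inequality and the ergodic theorem.

For the second limit, note that the law of $\Theta'$ has the density
\begin{equation}
\prod_{v\in Z}\phi_v,\qquad \phi_v=1+p\,(\ind_{\Q'_v}-\ind_{\Q_v}),
\end{equation}
with respect to the law of $\Theta$. The second moment of this density is at most
$(1+p^2)^{|Z|}\le e^{\tau^2}$. By the Cauchy-Schwarz inequality, ergodic averages
evaluated at $\Theta'$ therefore have the same limits in probability as at
$\Theta$. Given $\Theta'$, the events $\{v\in Y\}$ are independent, with
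probabilities
\[
p\,\ind_{\Q'_v}/\phi_v=p\,\ind_{\Q'_v}\,[1+O(p)],
\]
evaluated at $\Theta'$. The argument for the first limit now applies, and proves
the claim.

By Lemma~\ref{lem:flip},
$\E[\tilde h_\Theta(0)\ind_{\Q'}]=-\E[\tilde h_\Theta(0)\ind_\Q]$. The two limits
in Eq.~(\ref{eq:lln}) therefore add up to at least $\kappa-\kappa/2$. Since
$p|Z|/L\to\tau/d$, dividing Eq.~(\ref{eq:boundary}) by $L$ gives
\begin{equation}
\frac{\tau\kappa}{2d}\le C_0 .
\end{equation}
The constants $\kappa$, $d$, and $C_0$ do not depend on $\tau$, so this is false
for large $\tau$. Assumption (\ref{eq:assume}) is untenable, and
Theorem~\ref{thm:main} is proved. \qed

\section{Conclusions}
\label{sec:conclusions}

We have proved that the bimodal spin glass on the square lattice is not a
paramagnet at $T=0$. Its correlations are not summable in any
translation-invariant state of minimal energy. The susceptibility and the
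finite-size correlation length diverge regardless of the order of the limits
$L\to\infty$ and $T\to0$.

The hyperscaling inequality turns part of the debate on the free energy into a
theorem. The pairs $(n,A)=(1,2)$ of Ref.~\onlinecite{source} and $(2,4)$ of
Ref.~\onlinecite{saul} both saturate it. In particular, $n=1$ for the decay length
excludes the naive value $A=4$ without any scaling hypothesis. If the correlation
length is algebraic, as more recent work indicates, then no positive $A$ is
possible. The law $C_{\rm V}\sim T^3$ of Ref.~\onlinecite{thm} would imply
$\nu\ge2$. In that case the length $\Delta e^{-1/2}\sim T^{-2}$, at which our
estimate allows thermal excitations to cut the level lines, coincides with the
crossover length proposed there.

Several questions remain open. We have not shown that $\xi$ is finite for $T>0$,
or that there is long-range order at $T=0$. Our results do not by themselves
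decide between activated and algebraic scaling. The rates in
Theorem~\ref{thm:hyper} hold along a sequence of temperatures, and the bound
$\nu\ge1/2$ lies far below the numerical estimates. By part (iv) of the Corollary,
any subexponential upper bound on the correlation length would now suffice to rule
out an activated specific heat.

\begin{thebibliography}{99}

\bibitem{edwards} S.~F.~Edwards and P.~W.~Anderson, J. Phys. F {\bf 5}, 965 (1975).

\bibitem{saul} L.~Saul and M.~Kardar, Phys. Rev. E {\bf 48}, R3221 (1993).

\bibitem{houdayer} J.~Houdayer, Eur. Phys. J. B {\bf 22}, 479 (2001).

\bibitem{kl} H.~G.~Katzgraber and L.~W.~Lee, Phys. Rev. B {\bf 71}, 134404 (2005).

\bibitem{wang} J.-S.~Wang and R.~H.~Swendsen, Phys. Rev. B {\bf 38}, 4840 (1988).

\bibitem{lukic} J.~Lukic, A.~Galluccio, E.~Marinari, O.~C.~Martin, and G.~Rinaldi,
Phys. Rev. Lett. {\bf 92}, 117202 (2004).

\bibitem{source} H.~G.~Katzgraber, L.~W.~Lee, and I.~A.~Campbell, {\em Nontrivial
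critical behavior of the free energy in the two-dimensional Ising spin glass with
bimodal interactions}, arXiv preprint (October 2005).

\bibitem{jorg} T.~J\"org, J.~Lukic, E.~Marinari, and O.~C.~Martin,
Phys. Rev. Lett. {\bf 96}, 237205 (2006).

\bibitem{klc07} H.~G.~Katzgraber, L.~W.~Lee, and I.~A.~Campbell,
Phys. Rev. B {\bf 75}, 014412 (2007).

\bibitem{toldin} F.~Parisen Toldin, A.~Pelissetto, and E.~Vicari,
Phys. Rev. E {\bf 82}, 021129 (2010).

\bibitem{fernandez} L.~A.~Fernandez, E.~Marinari, V.~Martin-Mayor, G.~Parisi, and
J.~J.~Ruiz-Lorenzo, Phys. Rev. B {\bf 94}, 024402 (2016).

\bibitem{thm} C.~K.~Thomas, D.~A.~Huse, and A.~A.~Middleton,
Phys. Rev. Lett. {\bf 107}, 047203 (2011).

\bibitem{suto} A.~S\"ut\H{o}, Z. Phys. B {\bf 44}, 121 (1981).

\bibitem{chatterjee} S.~Chatterjee, {\em Spin glass phase at zero temperature in
the Edwards-Anderson model}, arXiv:2301.04112.

\bibitem{berger} N.~Berger and R.~J.~Tessler, {\em No percolation in low
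temperature spin glass}, arXiv:1610.02647.

\bibitem{josephson} B.~D.~Josephson, Proc. Phys. Soc. {\bf 92}, 269 (1967).

\bibitem{sokal} A.~D.~Sokal, J. Stat. Phys. {\bf 25}, 51 (1981).

\bibitem{bieche} I.~Bieche, R.~Maynard, R.~Rammal, and J.~P.~Uhry,
J. Phys. A {\bf 13}, 2553 (1980).

\bibitem{barahona} F.~Barahona, R.~Maynard, R.~Rammal, and J.~P.~Uhry,
J. Phys. A {\bf 15}, 673 (1982).

\bibitem{sebo} A.~Seb\H{o}, {\em Undirected distances and the postman-structure of
graphs}, J. Combin. Theory Ser. B {\bf 49}, 10 (1990).

\bibitem{seymour} P.~D.~Seymour, Proc. London Math. Soc. (3) {\bf 42}, 178 (1981).

\bibitem{imry} Y.~Imry and S.-k.~Ma, Phys. Rev. Lett. {\bf 35}, 1399 (1975).

\bibitem{aw} M.~Aizenman and J.~Wehr, Commun. Math. Phys. {\bf 130}, 489 (1990).

\bibitem{fulga} I.~C.~Fulga, B.~van Heck, J.~M.~Edge, and A.~R.~Akhmerov,
Phys. Rev. B {\bf 89}, 155424 (2014).

\bibitem{kimchi} I.~Kimchi, A.~Nahum, and T.~Senthil,
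Phys. Rev. X {\bf 8}, 031028 (2018).

\bibitem{kita} N.~Kita, {\em Odd cuts in bipartite grafts II: Structure and
universality of decapital distance components}, arXiv:2503.23973.

\end{thebibliography}

\end{document}
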